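\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Fixed subgroups of endomorphisms of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a word hyperbolic group, possibly with torsion. We prove that the fixed subgroup of every endomorphism of $G$ is quasiconvex and that its rank is bounded by a constant depending only on $G$. If $G$ is torsion-free, these subgroups fall into finitely many isomorphism classes. The proof of quasiconvexity also applies to the equalizer of two homomorphisms to $G$, one of which is a quasiconvex embedding, and it extends to relatively hyperbolic groups whose peripheral subgroups contain no non-abelian free subgroups. For instance, every endomorphism of a limit group has a finitely generated fixed subgroup.
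\end{abstract}

\maketitle

\section{Introduction}

The elements of a group $G$ left unchanged by an endomorphism $\phi$ form its {\it fixed subgroup}
$$
\Fix(\phi)=\{g\in G\mid \phi(g)=g\}.
$$
For a free group $G$ of finite rank, the two basic results on automorphisms hold for all endomorphisms. Gersten's theorem \cite{Ger} that $\Fix(\phi)$ is finitely generated was extended in this way by Goldstein and Turner \cite{GT}. The inequality $\rk\Fix(\phi)\le\rk G$, conjectured by Scott and proved by Bestvina and Handel \cite{BH}, was extended by Imrich and Turner \cite{IT}. For an automorphism of a hyperbolic group, $\Fix(\phi)$ is finitely generated (Paulin \cite{Pau}) and quasiconvex (Neumann \cite{Neu}), and Shor \cite{Sho} showed that only finitely many isomorphism types occur in a given torsion-free hyperbolic group. Minasyan and Osin \cite{MO} carried Neumann's theorem over to automorphisms of relatively hyperbolic groups.

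Our subject is the corresponding problem for endomorphisms of a hyperbolic group $G$: is $\Fix(\phi)$ always finitely generated, and is its rank bounded in terms of $G$? To our knowledge, even the first question has been answered only under additional assumptions, such as the following.

\begin{enumerate}
\item[(1)] The group $G$ is virtually free (see \cite{Sil} and references therein) or is a surface group \cite{JWZ}.

\item[(2)] The image of $\phi$ is quasiconvex. This case is due to Metaftsis and Sykiotis \cite{MS}, who treat symmetric endomorphisms of relatively hyperbolic groups with relatively quasiconvex image. See also \cite{Car} for uniformly continuous endomorphisms.

\item[(3)] The group $G$ is torsion-free, and either $\phi$ is injective or $G$ is {\it stably hyperbolic} in the sense of O'Neill and Turner \cite{OT}, i.e., every endomorphism has arbitrarily high powers with hyperbolic image. Here Lei and Zhang \cite{LZ}, building on \cite{Syk}, also bound the rank.
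\end{enumerate}

It was suggested in \cite{OT,LZ} that all hyperbolic groups might be stably hyperbolic, but this is not so. Let $K$ be a hyperbolic group with a finitely generated subgroup $N$ that is not finitely presented \cite{Rips}, and let $\rho\colon F\to N$ be an epimorphism from a free group of finite rank. Define an endomorphism of $G=K*\langle t\rangle*F$ by
$$
\phi(k)=k\ \ (k\in K),\qquad \phi(t)=t^2,\qquad \phi(f)=t\rho(f)t^{-1}\ \ (f\in F).
$$
For $n\ge1$ and $s=t^{2^{n-1}}$ we get $\phi^n(G)=\langle K,s^2,sNs^{-1}\rangle\cong K*\mathbb Z*N$. Thus no power of $\phi$ has a finitely presented image, let alone a quasiconvex one.

We show that none of the above assumptions is needed.

\begin{thm}\label{main}
For every hyperbolic group $G$ there is a constant $C$ such that, for every endomorphism $\phi$ of $G$, the subgroup $\Fix(\phi)$ is quasiconvex and has rank at most $C$. If $G$ is torsion-free, then the subgroups $\Fix(\phi)$ fall into finitely many isomorphism classes.
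\end{thm}

In the presence of torsion the rank bound seems to be new even for automorphisms. Torsion cannot always be removed by passing to a subgroup of finite index, in view of \cite{KW} and the recent preprint \cite{OAI}. The last assertion of the theorem appears as a condition on $G$ in \cite[Thm. 1.7]{WZZ}, and can now be omitted there.

Our approach to quasiconvexity has some resemblance to an argument of Minasyan and Osin \cite[Lemma 3.9, Cor. 3.11]{MO}. They compare a geodesic between two fixed elements with its image, and assign to each peripheral piece of the geodesic a {\it companion} in the image. Where a piece and its companion lie in the same coset, the geodesic is close to $\Fix(\phi)$. The other pieces are controlled by induction along the geodesic, each in terms of the part already travelled, so that only finitely many initial segments of a given length can occur. This argument requires the image of a geodesic to be a quasigeodesic, which fails for endomorphisms. We keep the companions in the relative case, but use only the direction in which a vertex sees its own image. Away from $\Fix(\phi)$ this direction varies slowly and dictates how the geodesic continues, and running an induction from both ends accounts for all but a bounded part of the geodesic. In a tree these directions are the edge orientations of Goldstein and Turner \cite{GT}, from whom we borrow this second ingredient.

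Since the method asks so little of $\phi$, it applies to homomorphisms defined on a subgroup.

\begin{thm}\label{eq}
Let $Q$ be a quasiconvex subgroup of a hyperbolic group $G$ and let $\phi\colon Q\to G$ be any homomorphism. Then $\Fix(\phi)=\{q\in Q\mid\phi(q)=q\}$ is quasiconvex in $G$.
\end{thm}

In other words, the equalizer of two homomorphisms to $G$ is finitely generated as soon as one of them is injective with quasiconvex image. For free groups this is the theorem of \cite{GT}. Some assumption is necessary, as the equalizer of an epimorphism $F_2\to\mathbb Z$ and the trivial map is not finitely generated.

A subgroup of a relatively hyperbolic group is called {\it elementary} if it is virtually cyclic or is conjugate into a peripheral subgroup.

\begin{thm}\label{rel}
Let $G$ be a finitely generated relatively hyperbolic group and let $\phi$ be an endomorphism of $G$ mapping every peripheral subgroup to an elementary subgroup. Then $\Fix(\phi)$ is relatively quasiconvex.
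\end{thm}

This contains the theorems of \cite{MO} and \cite{MS}. For many peripheral structures the assumption on $\phi$ is automatic.

\begin{cor}\label{cor}
Suppose that no peripheral subgroup of a finitely generated relatively hyperbolic group $G$ contains a non-abelian free subgroup. Then $\Fix(\phi)$ is relatively quasiconvex for every endomorphism $\phi$ of $G$. If the peripheral subgroups are virtually polycyclic, then $\Fix(\phi)$ is finitely presented.
\end{cor}

The last statement covers limit groups \cite{Dah} and fundamental groups of complete finite volume manifolds of pinched negative curvature \cite{Bow}. We do not know whether Theorem \ref{rel} holds for all endomorphisms, nor whether the last assertion of Theorem \ref{main} holds in the presence of torsion.

Section \ref{prelim} collects the results that we quote. In Section \ref{tech} we study self-maps of hyperbolic graphs, and in Section \ref{qc} we deduce Theorems \ref{eq} and \ref{rel}. The rank bound is proved in Section \ref{rank} by combining finite generation of $\Fix(\phi)$ with the structure theory of hyperbolic groups.

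\section{Preliminaries}\label{prelim}

\noindent{\bf Notation.} The rank of a group is its least number of generators. Finite groups count as virtually cyclic. Graphs are connected and carry the combinatorial metric $d$. A geodesic $p$ is regarded as the finite or infinite sequence $p(0),p(1),\dots$ of its vertices; $l(p)$ is its length and $p^{-1}$ is the reversed path. If a group $A$ acts on a graph, then $A_v$ and $A_\e$ are the stabilizers of a vertex $v$ and an edge $\e$.

\medskip
\paragraph{\bf Hyperbolic graphs.} The Gromov product $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ changes by at most $d(w,w')$ when $w$ is replaced with $w'$. It satisfies
\begin{equation}\label{gp}
(x|y)_w+(w|y)_x=d(w,x),\qquad d(w,x)-d(x,y)\le (x|y)_w\le d(w,x).
\end{equation}
For a hyperbolic graph we fix an integer $\delta\ge1$ such that
\begin{equation}\label{hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta
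\end{equation}
for all vertices $w,x,y,z$. Then every geodesic $[x,y]$ satisfies
\begin{equation}\label{near}
d(w,[x,y])\le (x|y)_w+3\delta .
\end{equation}

\paragraph{\bf Relatively hyperbolic groups.} Let $G$ be finitely generated and hyperbolic relative to $\{P_\lambda\}_{\lambda\in\Lambda}$. Then $\Lambda$ is finite and each $P_\lambda$ is finitely generated \cite{Osi}. We discard the finite $P_\lambda$, which affects none of our statements, and choose a finite generating set $X$ of $G$ such that $X_\lambda=X\cap P_\lambda$ generates $P_\lambda$ for each $\lambda$.

The {\it cusped graph} $Y$ of \cite{GM} is obtained from the Cayley graph of $G$ by adding vertices $(g,\lambda,n)$, where $g\in G$, $\lambda\in\Lambda$, $n\ge1$. We identify $(g,\lambda,0)$ with $g$ and call $n$ the {\it depth}. The vertex $(g,\lambda,n)$ is joined to $(g,\lambda,n+1)$ by a {\it vertical} edge, and to $(gh,\lambda,n)$ whenever $h\in P_\lambda$ and $0<|h|_{X_\lambda}\le2^n$. The vertices $(g',\lambda,n)$ with $g'\in gP_\lambda$ form the {\it horoball} over $gP_\lambda$. The graph $Y$ is locally finite, and $G$ acts freely on its vertices with finitely many orbits of each depth. A hyperbolic group corresponds to $\Lambda=\emptyset$, and then $Y$ is its Cayley graph.

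\begin{lem}[\cite{GM}, Thm. 3.25 and Lemma 3.26; \cite{Bow}]\label{cusp}
The graph $Y$ is hyperbolic and has the following properties.
\begin{enumerate}
\item[(a)] There is $c\ge0$ such that a geodesic joining two vertices of depth at least $n$ in the same horoball stays at depth at least $n-c$.
\item[(b)] If an infinite subgroup of $G$ fixes $\xi\in\partial Y$, then either it contains a loxodromic element or $\xi$ is the endpoint of a vertical ray.
\item[(c)] A non-elementary subgroup of $G$ contains a non-abelian free subgroup. An elementary subgroup that is not conjugate into any $P_\lambda$ is a quasiconvex subset of $Y$.
\end{enumerate}
\end{lem}

\begin{lem}[\cite{Hr}, Sections 6, 7 and Thm. 9.1]\label{hr}
Let $H\le G$. Suppose that for every $m$ the vertices of depth at most $m$ on geodesics of $Y$ with both endpoints in $H$ lie in a bounded neighborhood of $H$. Then $H$ is relatively quasiconvex. Every relatively quasiconvex subgroup is hyperbolic relative to finitely many of its intersections with conjugates of peripheral subgroups.
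\end{lem}

\paragraph{\bf Splittings.} The remaining results are needed only in Section \ref{rank}. A splitting of a group as a finite graph of groups is {\it reduced} if the group of every non-loop edge is proper in both adjacent vertex groups. A finitely generated group $A$ is {\it one-ended relative to} $H\le A$ if, in every action of $A$ on a tree with finite edge stabilizers in which $H$ fixes a vertex, so does $A$. A {\it Stallings--Dunwoody decomposition} is a splitting over finite subgroups whose vertex groups are finite or one-ended.

\begin{lem}[\cite{Lin}; see also \cite{GL1}, Section 2]\label{lin}
Let $L$ be an $r$-generated group whose finite subgroups have order at most $\kappa$. The number of edges in a reduced splitting of $L$ over finite subgroups is bounded by a constant $E(r,\kappa)$. The group $L$ has a Stallings--Dunwoody decomposition. Moreover, every infinite finitely generated subgroup $H\le L$ lies in a vertex group that is one-ended relative to $H$, for a suitable splitting of $L$ over finite subgroups.
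\end{lem}

The next lemma is due to Sela \cite{Sel} for torsion-free groups and to Weidmann and Reinfeldt \cite{WR} in general. Parts (a) and (b) are also stated in \cite[Section 2.2]{And}, and part (c) is a weak form of the existence of Makanin--Razborov diagrams.

\begin{lem}\label{wr}
Let $G$ be a hyperbolic group.
\begin{enumerate}
\item[(a)] In a sequence of epimorphisms $L_1\to L_2\to\cdots$ between finitely generated subgroups of $G$, all but finitely many are isomorphisms.
\item[(b)] The subgroups of $G$ isomorphic to a given finitely generated one-ended group form finitely many conjugacy classes.
\item[(c)] There are finitely generated groups $G_1,\dots,G_s$, each with a fixed Stallings--Dunwoody decomposition, such that every endomorphism of $G$ has the form $\pi\circ q$, where $q\colon G\to G_j$ is onto for some $j$ and $\pi\colon G_j\to G$ is injective on the one-ended vertex groups.
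\end{enumerate}
\end{lem}

We will use the canonical JSJ tree in the following form. Its elementary and quadratically hanging vertices are of type (a), and its rigid vertices are of type (b).

\begin{lem}[\cite{GL1}, Sections 3, 4]\label{jsj}
Let $A$ be a non-elementary hyperbolic group, one-ended relative to a finitely generated, possibly trivial, subgroup $H$. Let $\Aut_H(A)$ consist of the automorphisms fixing $H$ pointwise. There is a minimal $A$-tree with virtually cyclic edge stabilizers in which $H$ fixes a vertex, and the action extends to $A\rtimes\Aut_H(A)$. Each vertex stabilizer $A_v$ is hyperbolic and satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $A_v$ is virtually free or virtually a closed surface group, and $A_v\cap H$ is virtually cyclic.
\item[(b)] $A_v$ is non-elementary, and the elements of $\Aut_H(A)$ fixing $v$ induce only finitely many outer automorphisms of $A_v$.
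\end{enumerate}
\end{lem}

\begin{lem}[\cite{GL2}]\label{vf}
For a given hyperbolic group $A$, the vertex stabilizers of all minimal $A$-trees with virtually cyclic edge stabilizers fall into finitely many isomorphism classes.
\end{lem}

\begin{lem}\label{aut}
Let $A$ be a hyperbolic group.
\begin{enumerate}
\item[(a)] If $A$ is virtually free or virtually a closed surface group, then the ranks of $\Fix(\alpha)$, $\alpha\in\Aut(A)$, are bounded.
\item[(b)] If $A$ is torsion-free, then the groups $\Fix(\alpha)$, $\alpha\in\Aut(A)$, fall into finitely many isomorphism classes.
\end{enumerate}
\end{lem}

Part (a) follows by applying \cite{BH} or \cite{JWZ} to a characteristic free or surface subgroup of finite index. Part (b) is Shor's theorem \cite{Sho}; a published proof is given in \cite[Section 10]{LL}.

\section{Technical lemmas}\label{tech}

In this section $Y$ is any locally finite graph satisfying \eqref{hyp}, $H$ is a group acting on $Y$, and $\Theta$ is an $H$-equivariant map from the vertex set of $Y$ to itself. No continuity of $\Theta$ is assumed. We set
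$$
D=30\delta,\qquad M=5D.
$$

\begin{defn}[\bf Steady vertices]
A vertex $x$ is {\it steady} if $(\Theta x|\Theta x')_x\ge M$ for every vertex $x'$ with $d(x,x')\le M$. Otherwise it is {\it unsteady}.
\end{defn}

\begin{defn}[\bf Guided geodesics]
A geodesic segment or ray $p$ is {\it guided} if all its vertices are steady and
\begin{equation}\label{guided}
(u|\Theta u)_v\le3\delta
\end{equation}
whenever $u$ precedes $v$ on $p$ and $d(u,v)\le M$.
\end{defn}

By \eqref{near}, condition \eqref{guided} says that on leaving $u$ the path $p$ heads towards $\Theta u$. Subpaths, $H$-translates and pointwise limits of guided geodesics are again guided.

The first lemma shows that a geodesic consisting of steady vertices is guided inwards from both of its ends.

\begin{lem}\label{twoends}
If all vertices of a geodesic segment $p$ are steady, then $p=p'wp''$, where $p'$ and $(p'')^{-1}$ are guided and $l(w)\le6\delta$.
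\end{lem}

\begin{proof}
Let $a$ and $b$ be the initial and terminal vertices of $p$. Call a vertex $v$ of $p$ {\it positive} if $(a|\Theta v)_v\le\delta$ and {\it negative} if $(b|\Theta v)_v\le\delta$. Since $(a|b)_v=0$, every vertex is positive or negative by \eqref{hyp}. Note that $a$ is positive and $b$ is negative.

Suppose that $v$ is positive, $u$ precedes $v$, and $d(u,v)\le M$. Applying \eqref{hyp} twice, we obtain
$$
\delta\ge(a|\Theta v)_v\ge\min\{(a|u)_v,\ (u|\Theta u)_v,\ (\Theta u|\Theta v)_v\}-2\delta .
$$
Here $(a|u)_v=d(u,v)\ge(u|\Theta u)_v$, and $(\Theta u|\Theta v)_v\ge M>3\delta$ because $v$ is steady. Hence \eqref{guided} holds. If in addition $d(u,v)>4\delta$, then $(v|\Theta u)_u>\delta$ by \eqref{gp}. As $(a|v)_u=0$, inequality \eqref{hyp} then shows that $u$ is positive.

Let $p(s)$ be the last positive vertex. Every integer greater than $4\delta$ is a sum of integers from the interval $(4\delta,M]$, so $p(i)$ is positive for all $i<s-4\delta$. Let $p'$ be the initial segment of $p$ ending at $p(\max\{0,s-4\delta-1\})$, and let $p''$ be the terminal segment starting at $p(\min\{s+1,l(p)\})$. All vertices of $p'$ are positive, so $p'$ is guided by the previous paragraph. All vertices of $p''$ are negative, so $(p'')^{-1}$ is guided by symmetry. The remaining part of $p$ has length at most $4\delta+2\le6\delta$.
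\end{proof}

The next statement plays the role of the induction in \cite[Lemma 3.9]{MO}: a guided geodesic is determined, up to a bounded error, by the point where it starts.

\begin{lem}\label{cascade}
Let $p$ be a guided segment or ray and let $q$ be a guided ray such that $d(p(0),q(0))\le D$. Then every vertex $p(j)$ with $j\ge2D$ is within $9\delta$ of $q$. In particular, if $p$ is a ray, then $p$ and $q$ have the same endpoint in $\partial Y$.
\end{lem}

\begin{proof}
First assume that $2D\le j\le4D$. Put $x=p(0)$, $v=p(j)$, $y=q(0)$ and $z=q(M)$. Since both paths are guided and $x$ is steady, we have
$$
(v|\Theta x)_x\ge j-3\delta,\qquad (\Theta x|\Theta y)_x\ge M,
$$
$$
(\Theta y|z)_x\ge(\Theta y|z)_y-D\ge M-3\delta-D\ge j-3\delta .
$$
Two applications of \eqref{hyp} give $(v|z)_x\ge j-5\delta$, that is, $(x|z)_v\le5\delta$. On the other hand, $(x|y)_v\ge j-D>6\delta$ by \eqref{gp}. Therefore $(y|z)_v\le6\delta$ by \eqref{hyp}, and $d(v,q)\le9\delta$ by \eqref{near}.

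As $9\delta\le D$, the hypotheses of the lemma hold again for the part of $p$ starting at $v$ and a suitable subray of $q$. Every integer $j\ge2D$ is a sum of integers from $[2D,4D]$, so the general case follows by induction.
\end{proof}

We now combine the two lemmas. Fix a vertex $o$ and let $Z$ be the set of all vertices of geodesics with both endpoints in the orbit $Ho$.

\begin{prop}\label{ray}
Suppose that the unsteady vertices of $Z$ lie in a bounded neighborhood of $Ho$. Let $v_n\in Z$ satisfy $d(v_n,Ho)\to\infty$. Then there is a geodesic ray $r$ whose endpoint has infinite stabilizer in $H$ and such that some bounded neighborhood of $r$ meets $Hv_n$ for infinitely many $n$.
\end{prop}

\begin{proof}
We pass to subsequences without comment. We may assume that every $v_n$ is steady. Choose a geodesic through $v_n$ with endpoints in $Ho$, and let $p_n$ be its maximal subsegment that contains $v_n$ and consists of steady vertices. Each endpoint of $p_n$ belongs to $Ho$ or is adjacent to an unsteady vertex of $Z$. Hence these endpoints lie in a bounded neighborhood of $Ho$, and so in finitely many $H$-orbits.

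Write $p_n=p_n'w_np_n''$ as in Lemma \ref{twoends}. Reversing $p_n$ if necessary, we may assume that $v_n$ lies on $p_n'$ or on $w_n$. Then $l(p_n')\to\infty$. After translating $p_n$ and $v_n$ by elements of $H$, we may also assume that $p_n$ goes from $a$ to $h_nb$, where $h_n\in H$ and the vertices $a,b$ do not depend on $n$.

By local finiteness, we may suppose that the segments $p_n'$ converge to a guided ray $r$ starting at $a$. Let $\xi$ be its endpoint. By Lemma \ref{cascade} we have $d(v_n,r)\le2D+6\delta$, and the terminal vertex of $p_n'$ is within $9\delta$ of a vertex $r(s_n)$, where $s_n\to\infty$. It remains to show that the stabilizer of $\xi$ in $H$ is infinite.

{\it Case 1.} The lengths $l(p_n'')$ are bounded. Then the vertices $r(s_n)$ lie in a bounded neighborhood of $Ho$, so we may assume that they are distinct and that $r(s_n)=g_nr(s_1)$ for some $g_n\in H$. The subray of $r$ starting at $r(s_n)$ and the $g_n$-translate of the subray starting at $r(s_1)$ are guided and have the same origin. By Lemma \ref{cascade}, $g_n\xi=\xi$. The elements $g_n$ are pairwise distinct.

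{\it Case 2.} $l(p_n'')\to\infty$. We may suppose that the guided segments $h_n^{-1}(p_n'')^{-1}$ converge to a guided ray $r'$ starting at $b$. Let $\xi'$ be its endpoint. By Lemma \ref{cascade}, the initial vertex of $p_n''$ is within $9\delta$ of some vertex $h_nr'(t_n)$. Thus
$$
d(r(s_n),h_nr'(t_n))\le9\delta+6\delta+9\delta\le D .
$$
Applying Lemma \ref{cascade} to the subrays of $r$ and $h_nr'$ starting at these two vertices, we get $h_n\xi'=\xi$. Hence all the elements $h_nh_1^{-1}$ fix $\xi$. There are infinitely many of them because $d(a,h_nb)=l(p_n)\to\infty$.
\end{proof}

\section{Quasiconvexity of the fixed subgroup}\label{qc}

Let $G$ be a finitely generated relatively hyperbolic group with cusped graph $Y$. We use the terminology of Section \ref{tech} for a subgroup $H\le G$ and the vertex $o=1$.

\begin{lem}\label{crit}
Suppose that there is an $H$-equivariant map $\Theta$ for which the unsteady vertices of $Z$ lie in a bounded neighborhood of $H$. Then $H$ is relatively quasiconvex.
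\end{lem}

\begin{proof}
Otherwise Lemma \ref{hr} provides vertices $v_n\in Z$ of bounded depth such that $d(v_n,H)\to\infty$. By Proposition \ref{ray}, we may assume that they stay within bounded distance of a ray $r$ whose endpoint $\xi$ has infinite stabilizer in $H$. We apply Lemma \ref{cusp}(b) to this stabilizer. If it contains a loxodromic element $h$, then $r$ lies in a bounded neighborhood of $\langle h\rangle\subseteq H$, and so $d(v_n,H)$ is bounded. If $\xi$ is the endpoint of a vertical ray, then the depth tends to infinity along $r$, and so the $v_n$ take only finitely many values. Both alternatives contradict the choice of $v_n$.
\end{proof}

The following remark goes back to Neumann \cite{Neu}; see also \cite[Lemma 4.2]{MO}.

\begin{lem}\label{almost}
Let $Q\le G$, let $\phi\colon Q\to G$ be a homomorphism, and let $S\subseteq G$ be finite. Then the elements $q\in Q$ with $q^{-1}\phi(q)\in S$ lie in finitely many right cosets of $\Fix(\phi)$.
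\end{lem}

\begin{proof}
If $q_1^{-1}\phi(q_1)=q_2^{-1}\phi(q_2)$, then $q_2q_1^{-1}\in\Fix(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eq}]
Here $Y$ is the Cayley graph of $G$ and $H=\Fix(\phi)$. Choose a $Q$-equivariant map $\nu\colon G\to Q$ sending each element to a closest element of $Q$, and put $\Theta=\phi\circ\nu$. This map is $H$-equivariant. Since $Q$ is quasiconvex, $Z$ lies in the $\sigma$-neighborhood of $Q$ for some $\sigma$.

If $x\in Z$ and $d(x,x')\le M$, then $d(\nu x,\nu x')\le2\sigma+2M$. Thus $(\nu x)^{-1}\nu x'$ belongs to a fixed finite subset of $Q$, and $d(\Theta x,\Theta x')\le B$ for a constant $B$ independent of $x$ and $x'$. By \eqref{gp},
\begin{equation}\label{disp}
(\Theta x|\Theta x')_x\ge d(x,\Theta x)-B .
\end{equation}
Consequently, an unsteady vertex $x\in Z$ satisfies $d(x,\Theta x)<M+B$, and then $q=\nu x$ satisfies $d(q,\phi(q))<M+B+\sigma$. By Lemma \ref{almost}, $q$ and $x$ lie in a bounded neighborhood of $H$. Lemma \ref{crit} completes the proof.
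\end{proof}

Now let $\phi$ be as in Theorem \ref{rel}. Call an index $\lambda$ {\it parabolic} if $\phi(P_\lambda)$ is conjugate into a peripheral subgroup. For such $\lambda$ choose $f_\lambda\in G$ and $\lambda'\in\Lambda$ with $\phi(P_\lambda)\le f_\lambda P_{\lambda'}f_\lambda^{-1}$. The next definition is modelled on \cite[Def. 3.3]{MO}.

\begin{defn}[\bf Companions]\label{comp}
For a parabolic index $\lambda$, the {\it companion} of the horoball over $gP_\lambda$ is the horoball over $\phi(g)f_\lambda P_{\lambda'}$. We put $\Theta g=\phi(g)$ for $g\in G$, and for $n\ge1$ we put
$$
\Theta(g,\lambda,n)=\begin{cases}(\phi(g)f_\lambda,\lambda',2n)&\text{if $\lambda$ is parabolic,}\\ \phi(g)&\text{otherwise.}\end{cases}
$$
\end{defn}

Thus $\Theta$ sends the vertices of positive depth in a horoball of parabolic index into its companion. The depth is doubled so that deep vertices are steady even when a horoball is its own companion. Observe that
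\begin{equation}\label{equiv}
\Theta(gx)=\phi(g)\Theta x
\end{equation}
for all $g\in G$ and all vertices $x$. In particular, $\Theta$ is $\Fix(\phi)$-equivariant.

\begin{lem}\label{deep}
All vertices of sufficiently large depth are steady for the map $\Theta$ of Definition \ref{comp}.
\end{lem}

\begin{proof}
Increasing the constant $c$ of Lemma \ref{cusp}(a), we may assume by Lemma \ref{cusp}(c) that $\phi(P_\lambda)$ is $c$-quasiconvex in $Y$ for every non-parabolic $\lambda$. Let $x=(g,\lambda,n)$, where $n\ge3M+c+3\delta$, and let $d(x,x')\le M$. Then $x'$ lies in the same horoball as $x$ and has depth at least $n-M$. Consider a geodesic $p$ from $\Theta x$ to $\Theta x'$.

If $\lambda$ is parabolic, both endpoints of $p$ lie in the companion horoball, so $p$ stays at depth at least $2(n-M)-c$. Otherwise both endpoints lie in $\phi(g)\phi(P_\lambda)$, so $p$ stays at depth at most $c$. Since $x$ has depth $n$, in either case $d(x,p)\ge n-2M-c\ge M+3\delta$. Hence $(\Theta x|\Theta x')_x\ge M$ by \eqref{near}.
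\end{proof}

\begin{proof}[Proof of Theorem \ref{rel}]
By Lemma \ref{deep}, every unsteady vertex has the form $x=gx_0$, where $g\in G$ and $x_0$ belongs to a fixed finite set. By \eqref{equiv} and local finiteness, there is $B$ such that $d(\Theta x,\Theta x')\le B$ whenever $x$ has this form and $d(x,x')\le M$. Thus \eqref{disp} holds, and for an unsteady vertex $x=gx_0$ we obtain
$$
d(x_0,\,g^{-1}\phi(g)\Theta x_0)=d(x,\Theta x)<M+B .
$$
It follows that $g^{-1}\phi(g)$ lies in a fixed finite set. By Lemma \ref{almost}, the unsteady vertices lie in a bounded neighborhood of $\Fix(\phi)$, and Lemma \ref{crit} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $P_\lambda$ contains no non-abelian free subgroup, then neither does its quotient $\phi(P_\lambda)$. So $\phi(P_\lambda)$ is elementary by Lemma \ref{cusp}(c), and Theorem \ref{rel} applies. If all $P_\lambda$ are virtually polycyclic, then by Lemma \ref{hr} the group $\Fix(\phi)$ is hyperbolic relative to finitely many finitely presented subgroups. Hence it is finitely presented.
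\end{proof}

\section{Rank of the fixed subgroup}\label{rank}

We first reduce the problem to automorphisms of finitely many groups. For free groups such a reduction was made by Imrich and Turner \cite{IT}, and a related retract theorem for torsion-free hyperbolic groups is due to Groves \cite{Gro}. Finite generation of the fixed subgroup, given by Theorem \ref{eq}, is used in Steps 1 and 2 below.

\begin{prop}\label{reduce}
For every hyperbolic group $G$ there is a finite list of hyperbolic groups with the following property. If $\phi$ is an endomorphism of $G$ and $H=\Fix(\phi)$ is infinite, then $H$ lies in a subgroup $A\le G$ such that $A$ is one-ended relative to $H$, $\phi$ restricts to an automorphism of $A$, and $A$ is isomorphic to a group from the list.
\end{prop}

\begin{proof}
Let $r=\rk G$ and let $\kappa$ bound the orders of finite subgroups of $G$.

{\it Step 1: construction of $A$.} By Lemma \ref{wr}(a), there is $N$ such that $\phi$ is injective on $L=\phi^N(G)$. Note that $H\le L$ and $\phi(L)\le L$. Lemma \ref{lin} gives a splitting of $L$ over finite subgroups with a vertex group $A\ge H$ that is one-ended relative to $H$. Being a vertex group of such a splitting, $A$ is finitely generated and undistorted in $L$. The group $\phi(A)$ is also one-ended relative to $H$, so it fixes a vertex of the Bass--Serre tree. The infinite group $H$ fixes only one vertex, and therefore $\phi(A)\le A$.

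{\it Step 2: $\phi(A)=A$.} Take a finite generating set of $H$ containing an element of infinite order. Let $h_1,\dots,h_m$ be all elements of infinite order among the generators and their pairwise products. Let $K_1,\dots,K_m$ be closed surface groups of genus $2$, and let $z_i$ generate a maximal cyclic subgroup of $K_i$. For $H\le B\le G$, define $\widehat B$ as the fundamental group of the star of groups with center $B$ and leaves $K_i$, where $h_i$ is identified with $z_i$. The group $\widehat G$ is hyperbolic by the combination theorem \cite{BF}, since $\langle z_i\rangle$ is malnormal in $K_i$. By normal forms, $\widehat B$ is a subgroup of $\widehat G$ with $\widehat B\cap G=B$, and the Bass--Serre tree of $\widehat B$ is a subtree of that of $\widehat G$.

We claim that $\widehat A$ is one-ended. Let it act on a tree with finite edge stabilizers. Each $K_i$ fixes a vertex, hence so does each $h_i$. Elements of finite order also fix vertices, so $H$ fixes a vertex by Serre's lemma \cite[I.6.5]{Ser}. Therefore $A$ fixes a vertex $v$. This is the only vertex fixed by $h_i$, and so every $K_i$ fixes $v$. Thus $\widehat A$ fixes $v$, and the claim follows from Stallings' theorem.

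Put $A_n=\phi^n(A)$. Since $\phi^n$ is injective on $A$ and fixes each $h_i$, all the groups $\widehat A_n$ are isomorphic to $\widehat A$. By Lemma \ref{wr}(b) for $\widehat G$, there are $n>l$ and $g\in\widehat G$ with $\widehat A_n=g\widehat A_lg^{-1}$. Let $u$ be the vertex with stabilizer $K_1$ in the Bass--Serre tree of $\widehat G$. The subgroup $gK_1g^{-1}\le\widehat A_n$ is not cyclic, so $gu$ is its only fixed vertex. Hence $gu$ lies in the Bass--Serre tree of $\widehat A_n$. The vertices of this subtree that belong to $\widehat Gu$ form a single $\widehat A_n$-orbit, so $g\in\widehat A_nK_1=\widehat A_n$. Thus $\widehat A_n=\widehat A_l$, and intersecting with $G$ gives $A_n=A_l$. As $\phi|_A$ is an injective endomorphism of $A$, it follows that $\phi(A)=A$.

{\it Step 3: $A$ is hyperbolic.} The composition of the inclusion $A\to G$ with $\phi^N\colon G\to L$ is an automorphism of $A$ followed by the undistorted inclusion $A\to L$. Both maps in this composition are Lipschitz for the word metrics. Hence $A$ is undistorted in $G$, and so it is hyperbolic.

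{\it Step 4: finiteness.} Take a reduced Stallings--Dunwoody decomposition $\mathcal A$ of $A$ and use it to refine the splitting of $L$ from Step 1. If we collapse all edges of the refinement that do not come from $\mathcal A$, we obtain a reduced splitting of $L$. So $\mathcal A$ has at most $E(r,\kappa)$ edges by Lemma \ref{lin}.

Let $U$ be a one-ended vertex group of $\mathcal A$. It is a vertex group of the refinement, so it is maximal among finitely generated one-ended subgroups of $L$. Write $\phi^N=\pi\circ q$, with $q\colon G\to G_j$, as in Lemma \ref{wr}(c). Then $\pi(G_j)=L$. By Step 2, $\phi^N$ maps some subgroup $U'\le A$ isomorphically onto $U$. The one-ended group $q(U')$ lies in a conjugate $U''$ of a one-ended vertex group of $G_j$. Now $\pi(U'')\cong U''$ is a one-ended subgroup of $L$ containing $U$, and hence $U\cong U''$.

Thus $\mathcal A$ has boundedly many edges, its edge groups have order at most $\kappa$, and its vertex groups belong to finitely many isomorphism classes depending only on $G$. These vertex groups are hyperbolic, so each has finitely many conjugacy classes of finite subgroups. Conjugating an edge monomorphism inside a vertex group does not change the fundamental group. This leaves finitely many possibilities for $A$ up to isomorphism.
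\end{proof}

Next we consider automorphisms of finite order. Our bounds will not depend on that order. Note that if the finite subgroups of a virtually cyclic group have order at most $\kappa$, then its rank is at most $\kappa+2$.

\begin{lem}\label{count}
Let $V$ be a group whose finite subgroups have order at most $\kappa$, and let $\alpha\in\Aut(V)$ have finite order. Suppose that $V\rtimes\langle\alpha\rangle$ acts without inversions on a tree $T$ with virtually cyclic edge stabilizers, and that $V$ has at most $e$ orbits of edges. If $\rk\Fix(\alpha|_{V_v})\le R$ for every vertex $v$ fixed by $\alpha$, then
$$
\rk\Fix(\alpha)\le3\kappa e+(3\kappa e+1)R .
$$
\end{lem}

\begin{proof}
The fixed set $T'$ of $\alpha$ is a non-empty subtree. It is preserved by $H=\Fix(\alpha)$, which is the centralizer of $\alpha$ in $V$. Fix an edge $\e$ of $T'$. If $g\in V$ and $g\e$ lies in $T'$, then $g^{-1}\alpha g$ is an element of finite order in the coset $V_\e\alpha$. If $g_1^{-1}\alpha g_1$ and $g_2^{-1}\alpha g_2$ are conjugate by an element of $V_\e$, then $g_2\in Hg_1V_\e$. So the number of $H$-orbits in $V\e\cap T'$ is at most the number of $V_\e$-conjugacy classes of elements of finite order in $V_\e\alpha$.

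We claim that this number is at most $3\kappa$. This is clear if $V_\e$ is finite. Otherwise $V_\e\langle\alpha\rangle$ acts on $\mathbb R$ by isometries, with finite kernel and discrete infinite image. Every isometry is induced by at most $\kappa$ elements of $V_\e\alpha$, and an element of finite order induces the identity or a reflection. Any two reflections induced by $V_\e\alpha$ differ by an element of the cyclic group of translations induced by $V_\e$. Conjugation by a translation $\tau$ multiplies a reflection by $\tau^2$. Hence these reflections form at most two classes, and the claim follows.

Thus the graph $T'/H$ has at most $3\kappa e$ edges and at most $3\kappa e+1$ vertices. Its vertex groups are $H\cap V_v=\Fix(\alpha|_{V_v})$, and the inequality follows from Bass--Serre theory.
\end{proof}

\begin{lem}\label{finord}
For every hyperbolic group $V$, the ranks of $\Fix(\alpha)$ are bounded as $\alpha$ ranges over the automorphisms of $V$ of finite order.
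\end{lem}

\begin{proof}
Let $\kappa$ bound the orders of finite subgroups of $V$. We may assume that $V$ is non-elementary.

{\it Case 1.} $V$ is one-ended. Take the tree of Lemma \ref{jsj} for the trivial subgroup $H$, and subdivide its edges to avoid inversions. It does not depend on $\alpha$. By Lemma \ref{count}, it suffices to bound $\rk\Fix(\alpha|_{V_v})$ for the vertices $v$ fixed by $\alpha$. Conjugating $\alpha$ by an inner automorphism, we may assume that $v$ belongs to a fixed finite set. If $v$ is of type (a) or is the midpoint of an edge, we use Lemma \ref{aut}(a).

Let $v$ be of type (b) and put $U=V_v$. The restrictions $\alpha|_U$ represent finitely many outer classes, so we may fix one class and a representative $\alpha_0$ of finite order. Any representative $\alpha_1$ of finite order is induced by an element $g\alpha_0$, $g\in U$, of the hyperbolic group $U\rtimes\langle\alpha_0\rangle$. Some power of $g\alpha_0$ lies in the center of $U$, which is finite, so $g\alpha_0$ has finite order. A hyperbolic group has finitely many conjugacy classes of such elements. Hence the groups $\Fix(\alpha_1)$ fall into finitely many isomorphism classes, and each of them is finitely generated by Theorem \ref{eq}.

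{\it Case 2.} $V$ has infinitely many ends. Let $T$ be the Bass--Serre tree of a reduced Stallings--Dunwoody decomposition of the hyperbolic group $V\rtimes\langle\alpha\rangle$. It has no vertices of degree $1$ and is neither a point nor a line. Erase all vertices of degree $2$ and then subdivide each edge at its midpoint. Every stabilizer $V_v$ is finite or is a maximal one-ended subgroup of $V$. The latter subgroups are hyperbolic and form finitely many conjugacy classes. By Case 1 and Lemma \ref{count}, it remains to bound the number $e$ of edges of $T/V$ independently of $\alpha$.

With the convention $1/\infty=0$, consider the following sum over the edges and vertices of $T/V$:
$$
\chi=\sum_\e\frac1{|V_\e|}-\sum_v\frac1{|V_v|}.
$$
It does not change when we collapse a non-loop edge whose group equals an adjacent vertex group. Passing to a reduced splitting, we get $\chi\le E(\rk V,\kappa)$ by Lemma \ref{lin}. On the other hand, $\chi=\sum_v\omega(v)$, where
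$$
\omega(v)=\sum_{\e\ni v}\frac1{2|V_\e|}-\frac1{|V_v|}.
$$
Let $k(v)$ be the degree of $v$ in $T/V$ and let $\deg v\ge k(v)$ be the degree of its lifts in $T$. If $V_v$ is finite, then $\omega(v)=(\deg v-2)/(2|V_v|)$. If $V_v$ is infinite, then $\omega(v)\ge k(v)/(2\kappa)$. Thus $\omega$ vanishes at the midpoints, while $\omega(v)\ge k(v)/(6\kappa)$ at all other vertices, since they have $\deg v\ge3$. Each edge has exactly one endpoint that is not a midpoint. Therefore $e\le6\kappa\chi\le6\kappa E(\rk V,\kappa)$.
\end{proof}

To pass from arbitrary automorphisms to those of finite order, we use the JSJ tree relative to the fixed subgroup, as Guirardel and Levitt do in their proof of the Scott conjecture \cite{GL1}.

\begin{proof}[Proof of Theorem \ref{main}]
The subgroup $H=\Fix(\phi)$ is quasiconvex by Theorem \ref{eq} with $Q=G$. Virtually cyclic subgroups of $G$ have bounded rank, so we may assume that $H$ is non-elementary. Let $A$ be given by Proposition \ref{reduce} and let $\alpha=\phi|_A\in\Aut_H(A)$.

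Consider the tree of Lemma \ref{jsj} for $A$ and $H$. Since $H$ is not virtually cyclic, it fixes a unique vertex $v$, and $v$ is of type (b). By uniqueness, $\alpha$ fixes $v$. Hence a positive power of $\alpha$ acts on $V=A_v$ as conjugation by an element of $V$. This element centralizes the non-elementary subgroup $H$, so it has finite order. Thus $\alpha|_V$ has finite order, and its fixed subgroup is $H$.

By Proposition \ref{reduce} and Lemma \ref{vf}, the hyperbolic group $V$ belongs to one of finitely many isomorphism classes depending only on $G$. Lemma \ref{finord} now bounds the rank of $H$ independently of $\phi$.

Finally, let $G$ be torsion-free. By Proposition \ref{reduce}, every non-trivial subgroup $\Fix(\phi)$ is isomorphic to the fixed subgroup of an automorphism of one of finitely many torsion-free hyperbolic groups. The last assertion of the theorem therefore follows from Lemma \ref{aut}(b).
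\end{proof}

\begin{thebibliography}{99}

\bibitem{And} S. Andr\'e, Hyperbolicity and cubulability are preserved under elementary equivalence, {\it Geom. Topol.} {\bf 24} (2020), 1075--1147.

\bibitem{BF} M. Bestvina, M. Feighn, A combination theorem for negatively curved groups, {\it J. Differential Geom.} {\bf 35} (1992), 85--101; addendum, {\bf 43} (1996), 783--788.

\bibitem{BH} M. Bestvina, M. Handel, Train tracks and automorphisms of free groups, {\it Ann. of Math.} {\bf 135} (1992), 1--51.

\bibitem{Bow} B. H. Bowditch, Relatively hyperbolic groups, {\it Internat. J. Algebra Comput.} {\bf 22} (2012), 1250016.

\bibitem{Car} A. Carvalho, On uniformly continuous endomorphisms of hyperbolic groups, arXiv:2102.08294.

\bibitem{Dah} F. Dahmani, Combination of convergence groups, {\it Geom. Topol.} {\bf 7} (2003), 933--963.

\bibitem{Ger} S. M. Gersten, Fixed points of automorphisms of free groups, {\it Adv. Math.} {\bf 64} (1987), 51--85.

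\bibitem{GT} R. Z. Goldstein, E. C. Turner, Fixed subgroups of homomorphisms of free groups, {\it Bull. London Math. Soc.} {\bf 18} (1986), 468--470.

\bibitem{Gro} D. Groves, Test elements in torsion-free hyperbolic groups, {\it New York J. Math.} {\bf 18} (2012), 651--656.

\bibitem{GM} D. Groves, J. F. Manning, Dehn filling in relatively hyperbolic groups, {\it Israel J. Math.} {\bf 168} (2008), 317--429.

\bibitem{GL1} V. Guirardel, G. Levitt, Splittings and automorphisms of relatively hyperbolic groups, {\it Groups Geom. Dyn.} {\bf 9} (2015), 599--663.

\bibitem{GL2} V. Guirardel, G. Levitt, Vertex finiteness for splittings of relatively hyperbolic groups, {\it Israel J. Math.} {\bf 212} (2016), 729--755.

\bibitem{Hr} G. C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, {\it Algebr. Geom. Topol.} {\bf 10} (2010), 1807--1856.

\bibitem{IT} W. Imrich, E. C. Turner, Endomorphisms of free groups and their fixed points, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 105} (1989), 421--422.

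\bibitem{JWZ} B. Jiang, S. Wang, Q. Zhang, Bounds for fixed points and fixed subgroups on surfaces and graphs, {\it Algebr. Geom. Topol.} {\bf 11} (2011), 2297--2318.

\bibitem{KW} I. Kapovich, D. T. Wise, The equivalence of some residual properties of word-hyperbolic groups, {\it J. Algebra} {\bf 223} (2000), 562--583.

\bibitem{LZ} J. Lei, Q. Zhang, Explicit bounds for fixed subgroups of endomorphisms of free products, arXiv:2301.00171.

\bibitem{LL} G. Levitt, M. Lustig, Automorphisms of free groups have asymptotically periodic dynamics, {\it J. Reine Angew. Math.} {\bf 619} (2008), 1--36.

\bibitem{Lin} P. A. Linnell, On accessibility of groups, {\it J. Pure Appl. Algebra} {\bf 30} (1983), 39--46.

\bibitem{MS} V. Metaftsis, M. Sykiotis, On the quasiconvexity of the fixed subgroup of endomorphisms of relatively hyperbolic groups, arXiv:1304.4036.

\bibitem{MO} A. Minasyan, D. Osin, Fixed subgroups of automorphisms of relatively hyperbolic groups, {\it Q. J. Math.} {\bf 63} (2012), 695--712.

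\bibitem{Neu} W. D. Neumann, The fixed group of an automorphism of a word hyperbolic group is rational, {\it Invent. Math.} {\bf 110} (1992), 147--150.

\bibitem{OT} J. C. O'Neill, E. C. Turner, Test elements and the retract theorem in hyperbolic groups, {\it New York J. Math.} {\bf 6} (2000), 107--117.

\bibitem{OAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint (2026), github.com/openai/math.

\bibitem{Osi} D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, {\it Mem. Amer. Math. Soc.} {\bf 179} (2006), no. 843.

\bibitem{Pau} F. Paulin, Points fixes des automorphismes de groupe hyperbolique, {\it Ann. Inst. Fourier} {\bf 39} (1989), 651--662.

\bibitem{Rips} E. Rips, Subgroups of small cancellation groups, {\it Bull. London Math. Soc.} {\bf 14} (1982), 45--47.

\bibitem{Sel} Z. Sela, Diophantine geometry over groups: the elementary theory of a hyperbolic group, {\it Proc. London Math. Soc.} {\bf 99} (2009), 217--273.

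\bibitem{Ser} J.-P. Serre, {\it Trees}, Springer, 1980.

\bibitem{Sho} J. Shor, {\it On fixed subgroups of automorphisms in hyperbolic groups}, Ph.D. thesis, Columbia University, 1999.

\bibitem{Sil} P. V. Silva, Fixed points of endomorphisms of virtually free groups, {\it Pacific J. Math.} {\bf 263} (2013), 207--240.

\bibitem{Syk} M. Sykiotis, Fixed subgroups of endomorphisms of free products, {\it J. Algebra} {\bf 315} (2007), 274--278.

\bibitem{WZZ} K. Wang, Q. Zhang, D. Zhao, Classification of fixed subgroups of endomorphisms in free-abelian times surface groups, arXiv:2511.12871.

\bibitem{WR} R. Weidmann, C. Reinfeldt, Makanin--Razborov diagrams for hyperbolic groups, {\it Ann. Math. Blaise Pascal} {\bf 26} (2019), 119--208.

\end{thebibliography}

\end{document}
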